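\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\mc}{\mathcal}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Count}{\operatorname{Count}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\pin}{\psi_{\mathrm{in}}}

\title{Incompressibility of Random Quantum Circuits\\ up to a Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, with high probability, an all-to-all or brickwork circuit of $T$ Haar-random two-qubit gates on $n$ qubits cannot be approximated at any fixed fidelity with fewer than $cT$ gates, for $\mathrm{poly}(n)\le T\le 4^n/n$. The constant $c>0$ depends only on the fidelity, and the approximating circuit may use ancillas and randomness. This is optimal up to the value of $c$; the best earlier bound was $\Omega(T/\log T)$. The same rate holds for the output state up to $T=2^n/n$, and for the resource-dependent complexity of Araiza, Chen, Junge and Wu on tensor powers. The proof shows that each random gate contributes $\Omega(\log T)$ bits of entropy even when the circuit is viewed at constant resolution.
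\end{abstract}

\section{Introduction}

\noindent\textit{Background.}---Brown and Susskind \cite{BS} predicted that the complexity of a generic circuit is proportional to its length for an exponentially long time. Araiza, Chen, Junge and Wu \cite{ACJW} studied this prediction through a Lipschitz complexity $C_S^{\cb}$, which is attached to a gate set $S$ and bounds the gate count from below. For any gate distribution with a spectral gap, they showed that $l\le L$ random gates have complexity at least $l\kappa(S)/(8L)$ with probability at least $l/(4(l+L))$. Here $L$ is a mixing time and $\kappa(S)$ is the saturation scale. The guaranteed probability is at most $1/8$, and for two-qubit gates $C_S^{\cb}$ never exceeds $2n$.

For the gate count of $T$ Haar-random two-qubit gates, the bound $T/\mathrm{poly}(n)$ was proved for exact implementation in \cite{HFKEH}. At constant error, the method of unitary designs \cite{BHH,BCHKP} led to $\Omega(T/n^4)$ for $T=O(2^{n/2})$ \cite{CHH}, and then to $\Omega(T/(n\log T))$ \cite{BH}. Li \cite{Li} obtained $\Omega(T/\log T)$ for all-to-all circuits and $T\le4^n$, by varying individual gates. He proved that $e^{cT}$ balls of constant radius carry almost none of the distribution of the circuit. The logarithm is lost because the standard net for circuits with $R$ gates has $e^{\Theta(R\log R)}$ points. At exponential times, this loss is a factor of order $n$.

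\medskip\noindent\textit{Our contribution.}---We remove the logarithm. For all-to-all and brickwork circuits with $T$ gates, and any fixed fidelity $\alpha\in(0,1)$, we prove
\begin{equation}\label{eq:intro}
\PP\big(cT\le \Count_\alpha\le T\big)\ \ge\ 1-e^{-cT/n^2},\qquad Cn^{100}\le T\le 4^n/n,
\end{equation}
where $c,C$ depend only on $\alpha$. The exponent $100$ has not been optimized. The estimate also holds for preparing the output state, with $2^n/n$ in place of $4^n/n$. It further holds for the convexified gate count used in \cite{ACJW}, and for their Lipschitz complexity when the gates act on sufficiently many copies of the system. For these gate distributions, their linear growth theorem thus becomes sharp in both slope and probability.

All these statements follow from one estimate: even $e^{cT\log T}$ balls of constant radius carry almost none of the distribution. The only mixing property we use is a spectral gap for the fourth moment.

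\medskip\noindent\textit{Definition of the Complexity Measures.}---Let $\mc H=(\mathbb C^2)^{\otimes n}$ with $n\ge2$, and $d=2^n$. Operators on $\mc H$ act on the first factor of $\mc K=\mc H\otimes\mathbb C^p$. We put $N=dp$ and treat two cases together:
\begin{itemize}
\item the \emph{state case}, where $p=1$ and $\pin=|0^n\rangle$;
\item the \emph{unitary case}, where $p=d$ and $\pin$ is maximally entangled.
\end{itemize}
Consider circuits of arbitrary two-qubit gates on $\mc H$ and any number of ancillas, which start in $|0\rangle$ and are discarded. We let $\Count_\alpha(U)$ be the least size of such a circuit whose output $\rho$ on input $\pin$ satisfies $\langle U\pin|\rho|U\pin\rangle\ge\alpha$.

Let $S$ be the set of all two-qubit gates on $\mc H$, and write $\ad_U(\rho)=U\rho U^\dagger$. The convexified gate count $l^S_\delta(U)$ is the least $R$ such that a mixture of circuits from $S^R$ is within diamond norm $\delta$ of $\ad_U$. For $S_m=\{s^{\otimes m}:s\in S\}$, the resource-dependent complexity of \cite{ACJW} is
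\begin{equation}
C^{\cb}_{S_m}(\ad_{U^{\otimes m}})=\sup\Big\{\|[U^{\otimes m},X]\| : X=X^\dagger,\ \sup_{s\in S}\|[s^{\otimes m},X]\|\le1\Big\},
\end{equation}
where $X$ acts on $\mc H^{\otimes m}$ and an arbitrary finite-dimensional environment.

\section{Preliminaries}

\subsection{Definitions and Basics}

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, $|\cdot|$ for the length of a vector, and $\tau=\tr/d$. Logarithms are natural. Relative entropy and mutual information are denoted by $\KL$ and $I$.

\begin{definition}
A distribution $\nu$ on unitaries of $\mc H$ is \emph{$(q,\lambda,\beta)$-admissible}, with $\lambda\in(0,1]$, if $U\sim\nu$ can be sampled jointly with traceless Hermitian unitaries $P_1,\dots,P_q$ such that $\tau(P_aP_b)=\delta_{ab}$ and the following hold.
\begin{enumerate}
\item[(A1)] For every $a$ and $\theta\in\mathbb R$, replacing $U$ by $e^{i\theta P_a}U$ preserves the law of $(U,P_1,\dots,P_q)$.
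\item[(A2)] $\|\E_\nu\ad_{U^{\otimes4}}-\E_{\mathrm{Haar}}\ad_{U^{\otimes4}}\|_{2\to2}\le1-\lambda$.
\item[(A3)] The operators $\Xi=\E\sum_aP_a^{\otimes2}$ and $\Xi'=\E\sum_a(U^\dagger P_aU)^{\otimes2}$ satisfy $d^{-2}\|\Xi\|_2\|\Xi'\|_2\le\beta\lambda q$.
\end{enumerate}
We set $B=nq/\lambda$.
\end{definition}

Condition (A2) implies the same bound for lower moments. To check (A3), note that $d^{-2}\|\Xi\|_2^2=\E\sum_{a,b}\tau(P_a\tilde P_b)^2$ for an independent copy $\tilde P$, and similarly for $\Xi'$.

\begin{example}\label{ex}
A step of the \emph{all-to-all} model applies a Haar gate from $SU(4)$ to a uniformly random pair. A step of the \emph{brickwork} model ($n$ even) applies two staggered layers of such gates on a ring, $n$ gates in total. For moments of order $2\le r\le\Theta(2^{2n/5})$, the respective gaps are $\Omega(n^{-1}\log^{-4}r)$ and $\Omega(\log^{-7}r)$ \cite[Section 1.2]{CHH}. For large $n$, (A2) therefore holds with $\lambda=c_0/n$ and $\lambda=c_0$, where $c_0$ is absolute.

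In the all-to-all model, take $q=1$ and let $P_1$ be $\sigma_z$ on a random member of the pair. Two independent pairs meet with probability at most $4/n$, so $d^{-2}\|\Xi\|_2^2$ and $d^{-2}\|\Xi'\|_2^2$ are at most $4/n$. In the brickwork model, take $q=n$ and $P_a=\sigma_z^a$. Both quantities are then at most $n$ by Bessel's inequality. Haar invariance gives (A1).

Both models are thus admissible with $\beta=4/c_0$ and $B=n^2/c_0$, and $l$ steps contain exactly $ql$ gates.
\end{example}

\subsection{Gaussian Observations and Estimates of Information}

Regard $\mc K$ as a real Euclidean space with $(x,y)=\operatorname{Re}\langle x|y\rangle$, and let $\gamma$ be its standard Gaussian measure. Let $\mc O$ be the orbit of $\pin$ under the unitaries of $\mc H$. Fix $t>0$. For a random $\psi\in\mc O$ and an independent $Z\sim\gamma$, put
\begin{equation}\label{eq:Delta}
Y=\sqrt t\,\psi+Z,\qquad \Delta(\psi):=\KL(\mathrm{Law}(Y)\|\gamma)=\frac t2-I(\psi;Y).
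\end{equation}
Thus $0\le\Delta(\psi)\le t/2$. For a random unitary $g$ independent of $(\psi,Z)$, its \emph{information gain} is $\mc J(g):=I(g;gY)$.

\begin{lemma}\label{lem:basic}
Let $(g,g')$ be random unitaries independent of $(\psi,Z)$.
\begin{enumerate}
\item \textbf{(Monotonicity)} $\mc J(g)=\Delta(\psi)-\Delta(g\psi)$. If $g,g'$ are independent, then $\mc J(g'g)\ge\mc J(g)$, with equality for deterministic $g'$.
\item \textbf{(Upper bound)} Let $x=\sqrt t(g\psi-\psi)$, and let $\mc L_\psi$ be a real subspace of dimension at most $k$ determined by $\psi$. Then
\[
\mc J(g)\le\tfrac k2\log(1+\E|x|^2)+\tfrac12\E\operatorname{dist}(x,\mc L_\psi)^2 .
\]
\item \textbf{(Continuity)} $\mc J(g)\le\mc J(g')+2+t^{3/2}\,\E\big(\|g-g'\|\,\|g-1\|^2\big)$.
\item \textbf{(Covering)} If $\mc V$ is a finite set of unit vectors and $\max_{v\in\mc V}|\langle v|\psi\rangle|\ge\alpha$ almost surely, then $\Delta(\psi)\ge\alpha^2t/4-\log(4|\mc V|)$.
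\end{enumerate}
\end{lemma}

Appendix~\ref{app:basic} contains the proof.

\section{Comparison of Complexities}

We show that low complexity, in any of the three senses, forces $U\pin$ to have constant overlap with a member of a small fixed set. Both propositions are proved in Appendix~\ref{app:compare}.

\subsection{Gate Complexity}

\begin{prop}\label{prop:count}
For each integer $R\ge n$ there is a set $\mc V$ of unit vectors with $\log|\mc V|\le C_\alpha R\log R$ such that $\Count_\alpha(U)\le R$ implies $\max_{v\in\mc V}|\langle v|U\pin\rangle|\ge\sqrt\alpha/2$.
\end{prop}

A mixture within diamond norm $\delta$ of $\ad_U$ has fidelity at least $1-\delta/2$ on $\pin$, and hence so does one of its components. Therefore
\begin{equation}\label{eq:convex}
l^S_\delta(U)\ge\Count_{1-\delta/2}(U),\qquad 0<\delta<2 .
\end{equation}

\subsection{Resource-Dependent Complexity}

On one copy, $C_S^{\cb}\le2n$. Indeed, twirling the qubits one at a time shows that any admissible observable $X$ is within distance $n$ of an operator acting trivially on $\mc H$. Tensor powers remove this obstruction. The observable we use is an analogue of the word length on a group; compare \cite{AJW}.

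\begin{prop}\label{prop:lip}
Let $R,m\ge1$ be integers with $D:=(n^2(m+1)^{16})^R\le2^{m-2}$. There is a set $\mc V$ of at most $4D$ unit vectors such that $C^{\cb}_{S_m}(\ad_{U^{\otimes m}})<R/4$ implies $\max_{v\in\mc V}|\langle v|U\pin\rangle|\ge1/2$.
\end{prop}

\section{Linear growth lower bound for random circuits}

Let $U_1,U_2,\dots$ be independent samples from a $(q,\lambda,\beta)$-admissible distribution, and write
\[
\mathbf U_l=U_l\cdots U_1,\qquad T=ql,\qquad T_*=\min\{T,N/n\}.
\]

\begin{prop}\label{prop:main}
For $\alpha\in(0,1)$ there are $c,C>0$, depending only on $\alpha$ and $\beta$, with the following property. If $T_*\ge CB^{50}$ and $\mc V\subset\mc K$ is a set of unit vectors with $\log|\mc V|\le cT_*\log T_*$, then
\begin{equation}\label{eq:main}
\PP\Big(\max_{v\in\mc V}|\langle v|\mathbf U_l\pin\rangle|\ge\alpha\Big)\le e^{-cT_*/B}.
\end{equation}
\end{prop}

For the models of Example~\ref{ex}, the order $T_*\log T_*$ is optimal. This follows from Proposition~\ref{prop:count} with $R=T$, and from the existence of constant-radius nets of size $e^{O(N)}$ in the unit sphere.

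\begin{theorem}\label{thm:main}
For $\alpha\in(0,1)$ there are $c,C>0$, depending only on $\alpha$ and $\beta$, such that if $T_*\ge CB^{50}$, then with probability at least $1-e^{-cT_*/B}$,
\begin{align}
l^S_{2-2\alpha}(\mathbf U_l)\ \ge\ \Count_\alpha(\mathbf U_l)&\ \ge\ cT_*,\label{eq:thm1}\\
C^{\cb}_{S_m}(\ad_{\mathbf U_l^{\otimes m}})&\ \ge\ cT_*\qquad\text{for all } m\ge T_*\log T_*.\label{eq:thm2}
\end{align}
\end{theorem}

In the all-to-all and brickwork models, all three complexities are at most $T$; for the last one this is the Leibniz rule. This gives \eqref{eq:intro}. Table~\ref{tab} compares the theorem with earlier bounds.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|}\hline
\textbf{Work}&\textbf{Complexity}&\textbf{Lower bound}&\textbf{Range}\\\hline
\cite{HFKEH}&exact gate count&$T/\mathrm{poly}(n)$&up to saturation\\
\cite{ACJW}&resource-dependent, one copy&$T\kappa(S)/(8L)=O(n)$&$T\le L$\\
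\cite{CHH}&constant error, states&$\Omega(T/n^4)$&$T=O(2^{n/2})$\\
\cite{BH}&constant error, unitaries&$\Omega(T/(n\log T))$&$T=O(4^n)$\\
\cite{Li}&constant error, unitaries&$\Omega(T/\log T)$&$T\le4^n$\\\hline
This paper&constant error, unitaries&$\Omega(T)$&$\mathrm{poly}(n)\le T\le4^n/n$\\
&constant error, states&$\Omega(T)$&$\mathrm{poly}(n)\le T\le2^n/n$\\
&resource-dependent, many copies&$\Omega(T)$&$\mathrm{poly}(n)\le T\le4^n/n$\\\hline
\end{tabular}
\caption{Bounds for $T$ Haar-random two-qubit gates. The second row holds with positive probability, and the others with probability tending to one.}\label{tab}
\end{table}

The proof of Proposition~\ref{prop:main} follows $\Delta$ along the circuit, with $t$ a small multiple of $T_*\log T_*$. By (A1), we may insert $k$ random rotations of variance $u/t$ into a block of the circuit without changing its law. Let $F(u)$ be their average information gain. We show that, while $\Delta$ is of order $t$,
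\begin{equation}\label{eq:idea}
F(Ku)-F(u)\ge ck\qquad\text{for }1\le u\le t^{1/10}/K,
\end{equation}
where $K$ is a constant. Summing over scales gives a gain of order $\log t$ per gate.

To obtain \eqref{eq:idea}, we perturb an earlier gate by an angle of order $(Ku)^{-1/2}$. The perturbed block has the same law, but its rotation directions move by commutators. These new directions are resolved at variance $Ku/t$ and barely visible at variance $u/t$. Submodularity of entropy converts this difference into \eqref{eq:idea}.

Appendix~\ref{app:one} proves the required gain at a single scale. It is an information-theoretic counterpart of Li's estimate. Rotating individual gates, separating mixing from active segments, and balancing contraction against nearly orthogonal increments all appear in \cite{Li}. The new step is the passage through many scales in Appendix~\ref{app:many}. It adapts the Kaimanovich--Vershik inequality \cite{KV}, in the spirit of multiscale sum-product arguments \cite{Bou,Hoc}. Appendix~\ref{app:final} completes both proofs.

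\section{Conclusion}

After a polynomial initial period, all-to-all and brickwork circuits can be shortened by at most a constant factor, up to $4^n/n$ gates. This is the Brown--Susskind growth law with a slope independent of the system size.

Three questions remain. First, our argument gives nothing for $T<Cn^{100}$, where the bound of \cite{Li} still applies to all-to-all circuits. Second, our bound stays at order $4^n/n$ for larger $T$. This is the value that \cite{Li} reaches at $T=4^n$, and a comparison with nets of size $e^{\Theta(R\log R)}$ cannot exceed it. Third, (A1) requires continuous randomness, so finite gate sets, which \cite{ACJW} allows, are not covered.

\appendix

\section{Proof of Lemma \ref{lem:basic}}\label{app:basic}

We use the standard entropy inequalities
\begin{equation}\label{eq:DV}
\E_Pf\le\KL(P\|P_0)+\log\E_{P_0}e^f,\qquad P(A)\le\frac{\KL(P\|P_0)+1}{\log(1/P_0(A))}.
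\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
(1) The vector $gZ$ is standard Gaussian and independent of $(g,\psi)$, so $gY$ is a Gaussian observation of $g\psi$. For fixed $g$, the law of $gY$ has relative entropy $\Delta(\psi)$ with respect to $\gamma$. The chain rule gives $I(g;gY)=\Delta(\psi)-\Delta(g\psi)$. Applying this identity to $g\psi$ and $g'$ gives the rest.

(2) By independence, $\mc J(g)\le I(g;gY|\psi)=I(g;x+Z|\psi)$. Given $\psi$, choose an orthonormal basis adapted to $\mc L_\psi$. The Gaussian maximum-entropy bound gives at most $\sum_j\frac12\log(1+\E[x_j^2|\psi])$. Use Jensen's inequality for the coordinates in $\mc L_\psi$, and $\log(1+y)\le y$ for the others.

(3) For a fixed unitary $a$, let $f_a$ be the density of $aY$, and put $\bar f=\E f_{g'}$. For fixed $g,g'$, write $f_g=w+r$ with $w=\min(f_g,f_{g'})$, and let $\varepsilon=\int r$. Joint convexity and the formulas for shifted Gaussians give
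\[
\varepsilon\le\sqrt t\,\|g-g'\|,\qquad \int f_g^2/f_1\le e^{t\|g-1\|^2}.
\]
By the log-sum inequality,
\[
\KL\Big(f_g\,\Big\|\,\frac{\bar f+f_1}2\Big)\le\log2+\int w\log\frac w{\bar f}+\int r\log\frac r{f_1}.
\]
The first integral is at most $\int f_{g'}\log_+(f_{g'}/\bar f)\le\KL(f_{g'}\|\bar f)+1/e$. By Jensen's inequality, the second is at most $\varepsilon\log(\varepsilon^{-1}\int r^2/f_1)\le1/e+\varepsilon t\|g-1\|^2$. Now average over $(g,g')$, and use $\mc J(g)\le\E\KL(f_g\|f)$, which holds for every fixed density $f$.

(4) Multiply $\mc V$ by the fourth roots of unity. For the enlarged set, $\max_v(v,\psi)\ge\alpha':=\alpha/\sqrt2$. The function $f(y)=\alpha'\sqrt t\max_v(v,y)$ satisfies $\E f(Y)\ge\alpha'^2t$ and $\E_\gamma e^f\le4|\mc V|e^{\alpha'^2t/2}$. Apply \eqref{eq:DV}.
\end{proof}

We next record that small rotations behave almost like commuting translations. Write $J(H)=\mc J(e^{iH})$, and call a random Hermitian $H$ \emph{small} if $\E\|H\|^4\le4^{-4}t^{-3/2}$.

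\begin{lemma}\label{lem:sub}
If $H_1,H_2,H_3$ are independent and small, then
\begin{align}
J(H_1+H_2)&\ge J(H_1)-3,\label{eq:mono}\\
J(H_1+H_2+H_3)-J(H_1+H_2)&\le J(H_1+H_3)-J(H_1)+9.\label{eq:sub}
\end{align}
\end{lemma}

\begin{proof}
Let $A_j$ be any random Hermitian matrices, and put $y=\sum_j\|A_j\|$. Both $\prod_je^{iA_j}$ and $e^{i\sum_jA_j}$ are within $y$ of $1$, and within $y^2/2$ of $1+i\sum_jA_j$. Lemma~\ref{lem:basic}(3) gives
\begin{equation}\label{eq:prod}
\Big|\mc J\Big(\prod_je^{iA_j}\Big)-J\Big(\sum_jA_j\Big)\Big|\le2+t^{3/2}\E y^4 .
\end{equation}
For at most four small terms, the right side is at most $3$. With Lemma~\ref{lem:basic}(1), this proves \eqref{eq:mono}.

Put $g_j=e^{iH_j}$. Lemma~\ref{lem:basic}(1) and data processing give
\[
\mc J(g_2g_3g_1)-\E_{a\sim g_3}\mc J(a^\dagger g_2ag_1)=I(g_3;g_2g_3g_1Y)\le I(g_3;g_3g_1Y)=\mc J(g_3g_1)-\mc J(g_1).
\]
Apply \eqref{eq:prod} to the three products. For $a^\dagger g_2ag_1$, whose exponents sum to $H_1+H_2$, apply it with $H_3$ fixed and then average. Each replacement costs at most $3$.
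\end{proof}

Give the Hermitian matrices the inner product $\tau(AA')$. For a family $X=(X_j)$, let $\Sigma_X$ be the positive operator $A\mapsto\sum_j\tau(X_jA)X_j$. For a positive operator $\Sigma$, we write $J[\Sigma]=J(H)$, where $H$ is centered Gaussian with covariance $\Sigma/t$.

\section{Proofs of Propositions \ref{prop:count} and \ref{prop:lip}}\label{app:compare}

\begin{proof}[Proof of Proposition \ref{prop:count}]
A circuit with $R$ gates touches at most $2R$ ancillas. Replace each gate by a point of an $\alpha/(4R)$-net of $U(4)$ of size at most $(12R/\alpha)^{32}$. This changes the fidelity by at most $\alpha/2$, and leaves at most $((n+2R)^2(12R/\alpha)^{32})^R$ circuits.

For each resulting output $\rho$, fix an eigenbasis and put into $\mc V$ the at most $4/\alpha$ eigenvectors with eigenvalue at least $\alpha/4$. If $\langle\psi|\rho|\psi\rangle\ge\alpha/2$, these eigenvectors contribute at least $\alpha/4$. One of them therefore has $|\langle v|\psi\rangle|^2\ge\alpha/4$.
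\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lip}]
Let $\Pi_j$ project onto the span of the vectors $(V\pin)^{\otimes m}$, where $V$ is a product of $j$ gates from $S$. These projections increase with $j$. For fixed gate positions, $(V\pin)^{\otimes m}$ is a polynomial of degree at most $m$ in each gate entry. Hence $\operatorname{rank}\Pi_R\le D$.

Let $X=\sum_{j=0}^{R-1}(1-\Pi_j)$, with spectral decomposition $X=\sum_{j=0}^RjE_j$. For $g\in S_m$, both $g$ and $g^\dagger$ map the range of $\Pi_j$ into that of $\Pi_{j+1}$. Thus
\[
[X,g]=\sum_jE_{j+1}gE_j-\sum_jE_jgE_{j+1},\qquad \|[X,g]\|\le2 .
\]
Moreover, $X\pin^{\otimes m}=0$ and $X\ge R(1-\Pi_R)$. If the complexity of $U$ is below $R/4$, it follows that $\psi=U\pin$ satisfies $|\Pi_R\psi^{\otimes m}|^2>1/2$.

Suppose $r$ unit vectors satisfy this last inequality and have pairwise overlaps below $1/2$. The Gram matrix of their $m$-th tensor powers has norm at most $1+r2^{-m}$. Hence $r/2\le D(1+r2^{-m})$, so $r\le4D$. Take $\mc V$ to be a maximal such family.
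\end{proof}

\section{Information gain at one scale}\label{app:one}

Call a random unitary $V$ \emph{isotropic} if
\begin{equation}\label{eq:iso}
\E|\langle x|V^\dagger AV|\phi\rangle|^2\le\frac2N\,\tau(A^\dagger A)\,|x|^2\qquad\text{for all traceless }A,\ x\in\mc K,\ \phi\in\mc O .
\end{equation}

\begin{lemma}\label{lem:one}
For $\eta\in(0,1/2]$ there are $\sigma,c_1\in(0,1)$ and $t_0$ with the following property. Suppose $t_0\le t\le c_1N$ and $\Delta(\psi)\ge\eta t$. Let $A_1,\dots,A_M$ be fixed traceless Hermitian matrices with $\tau(A_aA_b)=\delta_{ab}$, such that $M$ and all $\|A_a\|$ are at most $\omega:=t^{1/25}$. If $V$ is isotropic and $D_a=V^\dagger A_aV$, then
\[
\E_VJ[\sigma\Sigma_D]\ge c_1M .
\]
\end{lemma}

\begin{proof}
We may assume $M\ge1$. Put
\[
\sigma=(\eta/200)^2,\qquad \ell=2\log(16/\eta),\qquad \delta=\sqrt{\sigma/t},\qquad L=\lceil\ell/(\delta^2M)\rceil,
\]
so that $\ell\le\delta^2LM\le2\ell$. For a standard Gaussian $\xi\in\mathbb R^M$, let $g_V(\xi)=\exp(i\delta\sum_a\xi_aD_a)$. The quantity to be bounded is $h=I(\xi;g_V(\xi)Y|V)$. Suppose that $h<c_1M$. For small $c_1$, this gives $Lh\le\eta t/2$.

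\medskip\noindent\textbf{Step I: a stationary chain.}
Start from $Y_0=Y$. At step $j$, draw fresh independent copies $V_j,\xi_j$ of $V,\xi$. Then draw $\xi_j'$ from the conditional law of $\xi$ given that $(V,g_V(\xi)Y)$ equals $(V_j,g_{V_j}(\xi_j)Y_{j-1})$. Set
\[
G_j=g_{V_j}(\xi_j')^\dagger g_{V_j}(\xi_j),\qquad Y_j=G_jY_{j-1},\qquad \psi_j=G_j\cdots G_1\psi,\qquad\zeta_j=\xi_j-\xi_j'.
\]
By induction, $(V_j,\xi_j',Y_j)$ has the law of $(V,\xi,Y)$. In particular, $\xi_j'$ is standard Gaussian. Finally, draw $v$ from the conditional law of $\psi$ given $Y=Y_L$.

Let $\PP$ be the joint law of $\psi$, $Z$, $(V_j,\xi_j,\xi_j')_{j\le L}$ and $v$. Let $\PP_0$ be the law under which all these variables are independent, with the same marginals. Expectations refer to $\PP$ unless indicated. The chain rule and \eqref{eq:Delta} give
\[
\mc D:=\KL(\PP\|\PP_0)=Lh+I(\psi;Y)\le(1-\eta)t/2 .
\]
Since $(v,Y_L)$ is distributed as the pair $\psi,Y$, the mean of its inner product is $\sqrt t$. Under $\PP_0$, the number $(v,G_L\cdots G_1Z)$ is standard normal. By \eqref{eq:DV}, its mean under $\PP$ is at most $\sqrt{2\mc D}$. Hence
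\begin{equation}\label{eq:overlap}
\E(v,\psi_L)\ge1-\sqrt{1-\eta}\ge\eta/2 .
\end{equation}
We contradict this by expanding $\psi_L$ into orthogonal increments.

\medskip\noindent\textbf{Step II: the main term.}
Define real-linear maps from $\mathbb R^M$ to $\mc K$ by
\[
\Lambda_jz=i\sum_az_aV_j^\dagger A_aV_j\psi_{j-1},\qquad\hat\Lambda_j=\mathbf 1_{\{\|\Lambda_j\|\le2\}}\Lambda_j,\qquad\tilde\Lambda_j=(1-\Pi_{j-1})\hat\Lambda_j .
\]
Here $\Pi_{j-1}$ is the real orthogonal projection onto the sum of the ranges of $\tilde\Lambda_1,\dots,\tilde\Lambda_{j-1}$. It has rank at most $LM$. Put $a_j=e^{-\delta^2|\zeta_j|^2/2}$, $\phi_0=\psi$ and $\phi_j=a_j\phi_{j-1}+\delta\tilde\Lambda_j\zeta_j$. The weights $a_L\cdots a_{j+1}$ increase with $j$ and lie in $[0,1]$, so summation by parts gives
\[
(v,\phi_L)\le a_1\cdots a_L+2\mathsf m,\qquad\mathsf m:=\max_{j'\le L}\Big|\delta\sum_{j\le j'}(v,\tilde\Lambda_j\zeta_j)\Big| .
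\]

Under $\PP_0$, the sum $\sum_j|\zeta_j|^2$ is twice a chi-square variable with $LM$ degrees of freedom. It is below $LM$ with probability at most $e^{-LM/16}$. By \eqref{eq:DV}, this event has $\PP$-probability at most $16t/(LM)\le16\sigma$. Thus $\E\, a_1\cdots a_L\le e^{-\ell/2}+16\sigma$.

Under $\PP_0$, given $v$, $\psi$ and all $V_j$, the sums defining $\mathsf m$ form a martingale with conditionally Gaussian increments. The maps $\tilde\Lambda_j$ have norm at most $2$ and orthogonal ranges, so the conditional variances sum to at most $8\delta^2$. The exponential maximal inequality gives $\PP_0(\mathsf m\ge y)\le2e^{-y^2/(16\delta^2)}$, and hence $\E_{\PP_0}e^{\mathsf m^2/(32\delta^2)}\le3$. By \eqref{eq:DV}, $\E\mathsf m^2\le32\delta^2(\mc D+\log3)\le32\sigma$. Altogether,
\begin{equation}\label{eq:mainterm}
\E(v,\phi_L)\le e^{-\ell/2}+16\sigma+12\sqrt\sigma<\eta/4 .
\end{equation}

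\medskip\noindent\textbf{Step III: the remainder.}
The difference $r_j=\psi_j-\phi_j$ satisfies $r_j=a_jr_{j-1}+e_j$, where $e_j=(G_j-a_j)\psi_{j-1}-\delta\tilde\Lambda_j\zeta_j$. Fix $j$ and drop it from the notation. Write $G=e^{-iH'}e^{iH}$, with $H=\delta\sum_a\xi_aD_a$ and $H'=\delta\sum_a\xi'_aD_a$. The second-order term of $G$ is $\Theta=H'H-H^2/2-H'^2/2$, and $\tau(\Theta)=-\delta^2|\zeta|^2/2$. Taylor expansion of $G$ and $a$ gives $e=e^{(1)}+e^{(2)}+e^{(3)}+e^{(4)}$, where
\[
e^{(1)}=\delta\Pi_{j-1}\hat\Lambda\zeta,\quad e^{(2)}=\delta(\Lambda-\hat\Lambda)\zeta,\quad e^{(3)}=(\Theta-\tau(\Theta))\psi_{j-1},\quad|e^{(4)}|\le(\|H\|+\|H'\|)^3 .
\]
Let $x=r_{j-1}$. The objects $x$, $\psi_{j-1}$ and $\Pi_{j-1}$ are jointly independent of $V_j$, so \eqref{eq:iso} applies conditionally on them. We estimate the four terms in turn, with $C$ an absolute constant.

\emph{First term.} By \eqref{eq:iso},
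\[
\E|\Lambda^{\mathsf T}\Pi_{j-1}x|^2\le\frac{2M}N\|x\|_{L^2}^2,\qquad \E\|\Pi_{j-1}\Lambda\|_2^2\le\frac{2LM^2}N .
\]
Since $\E|\zeta|^2\le4M$, we get $\E|(x,e^{(1)})|\le3\delta MN^{-1/2}\|x\|_{L^2}$.

If $z\sim\mc N(0,2I_M)$ and $\|A\|\le2$, diagonalization gives $\log\E e^{|Az|^2/32}\le\|A\|_2^2/8$. Given the past and $V_j$, the law of $\zeta$ has average relative entropy at most $h$ with respect to $\mc N(0,2I_M)$. So \eqref{eq:DV} yields
\[
\E|e^{(1)}|^2\le\delta^2(32h+8LM^2/N).
\]

\emph{Second term.} Apply \eqref{eq:iso} to $A=A_aA_b-\delta_{ab}1$, for which $\tau(A^\dagger A)\le\omega^2$. Given the past, $\E\|\Lambda^{\mathsf T}\Lambda-I_M\|_2^2\le2\omega^4/N$, so $\|\Lambda\|>2$ has conditional probability at most $\omega^4/N$. Also $\|\Lambda\zeta\|_{L^4}\le C\omega^2$. H\"older's inequality gives
\[
\E|(x,e^{(2)})|\le C\delta\omega^5N^{-3/4}\|x\|_{L^2},\qquad\|e^{(2)}\|_{L^2}\le C\delta\omega^3N^{-1/4}.
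\]

\emph{Third term.} The operator $\Theta-\tau(\Theta)$ is a combination of the $M^2$ operators $D_aD_b-\delta_{ab}1$. Its coefficients have $L^2$ norm at most $C\delta^2$. By \eqref{eq:iso} and Cauchy--Schwarz,
\[
\E|(x,e^{(3)})|\le C\delta^2\omega^3N^{-1/2}\|x\|_{L^2},\qquad\|e^{(3)}\|_{L^2}\le C\delta^2\omega^4 .
\]

\emph{Fourth term.} Gaussian moments give $\|e^{(4)}\|_{L^2}\le C\delta^3\omega^6$.

Since $N\ge t$ and $\delta\le t^{-1/2}$, we have shown that $\E|(r_{j-1},e_j)|\le\mu\|r_{j-1}\|_{L^2}$ and $\|e_j\|_{L^2}\le\mu'$, where
\[
\mu=3\delta MN^{-1/2}+C\omega^6t^{-5/4},\qquad\mu'=\delta(32h+8LM^2/N)^{1/2}+C\omega^6t^{-3/4}.
\]
As $0\le a_j\le1$, it follows that $\|r_j\|_{L^2}^2\le(\|r_{j-1}\|_{L^2}+\mu)^2+\mu'^2$. By induction,
\[
\|r_L\|_{L^2}\le L\mu+\sqrt L\,\mu'\le C_\eta\big(\sqrt{c_1}+t^{-1/100}\big).
\]
The last inequality uses $\delta^2LM\le2\ell$, $h<c_1M$ and $t\le c_1N$. For small $c_1$ and large $t_0$, the right side is below $\eta/4$. Together with \eqref{eq:mainterm}, this contradicts \eqref{eq:overlap}.
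\end{proof}

\section{Information gain across scales}\label{app:many}

Let $s\ge4n/\lambda$ and $t$ be integers, and put $k=qs$. A \emph{block} $\mathsf c$ consists of $4s$ independent samples $(U_j,P_{j,1},\dots,P_{j,q})$, divided into four consecutive segments of $s$ steps. Each segment carries $k$ \emph{directions}
\[
(U_j\cdots U_1)^\dagger P_{j,b}\,(U_j\cdots U_1).
\]
Denote the directions of the second segment by $Q_1,\dots,Q_k$, and those of the fourth by $X_1,\dots,X_k$.

Let $\theta\in\mathbb R^k$ have independent $\mc N(0,t^{-9/10})$ entries. Round them to the nearest multiple of $2\pi/t$ and reduce modulo $2\pi$. The result $\bar\theta$ takes at most $t^k$ values. After each step of the fourth segment, insert rotations generated by its operators $P_{j,b}$, with angles given by $\bar\theta$. The product of the block becomes
\begin{equation}\label{eq:block}
\mathsf U(\mathsf c,\bar\theta)=U_{4s}\cdots U_1\;e^{i\bar\theta_kX_k}\cdots e^{i\bar\theta_1X_1}.
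\end{equation}
By (A1), it has the same law as $U_{4s}\cdots U_1$.

\begin{prop}\label{prop:block}
For $\eta\in(0,1/2]$ there are $A_0,t_1$ and $c_2\in(0,1)$, depending only on $\eta$ and $\beta$, with the following property. Suppose $\max\{t_1,k^{50}\}\le t\le c_1N$ and $k\ge A_0\log t$. If $\psi$ is independent of $(\mathsf c,\bar\theta)$ and $\Delta(\psi)\ge\eta t$, then
\[
I\big(\bar\theta;\mathsf U(\mathsf c,\bar\theta)Y\,\big|\,\mathsf c\big)\ge c_2k\log t .
\]
\end{prop}

\begin{proof}
Throughout, $t_1$ is taken sufficiently large. The quantities $J$ and $\mc J$ are computed for a fixed block, and then averaged over $\mathsf c$ where indicated.

\medskip\noindent\textbf{Step I: isotropy.}
Let $V$ and $W$ be the products of the first and third segments. By (A2), their moment operators of order at most four differ from the Haar ones by at most $(1-\lambda)^s\le d^{-4}$.

For $x\in\mc K$ and $\phi\in\mc O$, we have $\langle x|V^\dagger AV|\phi\rangle=\tr(V^\dagger AVA')$, where $A'=\tr_{\mathbb C^p}|\phi\rangle\langle x|$ satisfies $\|A'\|_2^2\le|x|^2/p$. For traceless $A$, Schur orthogonality gives
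\[
\E|\tr(V^\dagger AVA')|^2\le\Big(\frac1{d^2-1}+d^{-4}\Big)\|A\|_2^2\|A'\|_2^2 .
\]
Hence $V$ is isotropic.

\medskip\noindent\textbf{Step II: the commutators span $\Omega(k^2)$ directions.}
Let $D_{aj}=i[Q_a,X_j]$. Let $\Gamma$, $\Gamma^Q$ and $\Gamma^X$ be the Gram matrices of the families $D$, $Q$ and $X$.

Consider two steps $j<j'$ of one segment, and let $U'=U_{j'-1}\cdots U_{j+1}$. The expected sum of the squared inner products between their directions is
\[
d^{-2}\,\E\tr\big[\Xi\,(U'^\dagger)^{\otimes2}\,\Xi'\,U'^{\otimes2}\big]\le\frac{q^2}{d^2-1}+\beta\lambda q(1-\lambda)^{j'-j-1},
\]
by (A2) and (A3). Directions within one step are orthonormal, and $k\le d^2-1$. Summing gives $\E\|\Gamma^Q\|_2^2,\ \E\|\Gamma^X\|_2^2\le\beta'k$, where $\beta'=2+2\beta$. These two matrices are independent, because each depends only on its own segment.

Now fix the second and fourth segments. After a common conjugation, an entry of $\Gamma$ has the form
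\[
f(W)=-\tau\big([Q,W^\dagger XW]\,[Q',W^\dagger X'W]\big),
\]
with fixed traceless Hermitian unitaries $Q,Q',X,X'$. The corresponding entry of $\Gamma^Q\otimes\Gamma^X$ is $f_0=\tau(QQ')\tau(XX')$.

Suppose first that $W$ is Haar distributed. Expand $f$ into four traces. The two with $Q,Q'$ cyclically adjacent each have mean $f_0$. The map $A\mapsto\E\,W^\dagger XWAW^\dagger X'W$ commutes with conjugations, has trace zero, and multiplies the identity by $\tau(XX')$. It therefore multiplies traceless matrices by $-\tau(XX')/(d^2-1)$. So the other two traces have mean $O(d^{-2})$.

A $y$-Lipschitz function on $U(d)$, in the Hilbert--Schmidt metric, has variance $O(y^2/d)$ \cite[Theorem 5.17]{Mec}. Since $f$ is $16d^{-1/2}$-Lipschitz, $\E(f-2f_0)^2=O(d^{-2})$.

The same bound holds for the actual law of $W$. Indeed, each nonconstant term of $(f-2f_0)^2$ is a bounded multiple of $d^{-r}\tr[A(W^\dagger)^{\otimes2r}A'W^{\otimes2r}]$, with $r\in\{1,2\}$ and $A,A'$ unitary. Its mean changes by $O(d^{r}d^{-4})=O(d^{-2})$. As $k^{50}\le d^2$, we conclude that
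\[
\E\|\Gamma-2\Gamma^Q\otimes\Gamma^X\|_2^2=O(k^4/d^2)\le1 .
\]
In particular, $\E\tr\Gamma\ge2k^2-k$ and $\E\|\Gamma\|_2^2\le(2\beta'k+1)^2$.

Let $\Pi_D$ be the spectral projection of $\Sigma_D$ for $[1,\infty)$, and let $M\le k^2$ be its rank. The operators $\Sigma_D$ and $\Gamma$ have the same nonzero eigenvalues, so $\tr\Gamma\le k^2+\sqrt M\|\Gamma\|_2$. Cauchy--Schwarz now gives $\E M\ge k^2/(6\beta')^2$.

A unit eigenvector in the range of $\Pi_D$ is a combination of the $D_{aj}$ whose coefficient vector has length at most $1$. It is therefore traceless, with operator norm at most $2k\le t^{1/25}$. Given the last three segments, the range of $\Pi_D$ has an orthonormal basis $(V^\dagger A_aV)_{a\le M}$ of such eigenvectors, with fixed $A_a$. Lemma~\ref{lem:one} yields
\begin{equation}\label{eq:comm}
\E J[\sigma\Pi_D]\ge\rho k^2,\qquad\rho:=c_1/(6\beta')^2 .
\end{equation}

\medskip\noindent\textbf{Step III: a gain at every scale.}
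Put $F(u)=\E J[u\Sigma_X]$ and $K=32/\rho$. Fix $1\le u\le t^{1/10}/K$, and define
\[
\epsilon=\sqrt{\frac\sigma{Ku}}\le\frac12,\qquad X_j^{a\pm}=e^{\mp i\epsilon Q_a}X_je^{\pm i\epsilon Q_a},\qquad\Sigma_*=\sum_{a=1}^k\sum_\pm\Sigma_{X^{a\pm}} .
\]
The family $X^{a\pm}$ is what $X$ becomes when the step carrying $Q_a$ is multiplied on the left by the corresponding rotation $e^{\pm i\epsilon P}$. By (A1), \emph{each family $X^{a\pm}$ has the same law as $X$}.

Every centered Gaussian $H$ with covariance at most $Ku\Sigma_*/t$ is small. Indeed, by Jensen's inequality it suffices to consider the largest covariance, and then
\[
\E\|H\|^4\le3(2k^2)^4t^{-9/5}\le4^{-4}t^{-3/2}.
\]
Pass from $u\Sigma_*$ to $Ku\Sigma_*$ by raising the $2k$ summands one at a time. At each stage apply \eqref{eq:sub}, where $H_1$ corresponds to the summand $u\Sigma_{X^{a\pm}}$, $H_3$ to its increment, and $H_2$ to all other summands. Averaging over the block gives
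\begin{equation}\label{eq:tele}
\E J[Ku\Sigma_*]-\E J[u\Sigma_*]\le2k\big(F(Ku)-F(u)+9\big).
\end{equation}

We bound the first term from below. Since $Q_a^2=1$, we have the exact identity
\[
X_j^{a+}-X_j^{a-}=-\sin(2\epsilon)\,D_{aj}.
\]
The inequality $y^2+z^2\ge(y-z)^2/2$ then gives $\Sigma_*\ge\frac12\sin^2(2\epsilon)\Sigma_D\ge\epsilon^2\Pi_D$. Thus $Ku\Sigma_*\ge\sigma\Pi_D$. By \eqref{eq:mono} and \eqref{eq:comm},
\begin{equation}\label{eq:low}
\E J[Ku\Sigma_*]\ge\rho k^2-3 .
\end{equation}

We bound the second term from above. Write $H=\sqrt{u/t}\sum_{a,\pm,j}\xi_j^{a\pm}X_j^{a\pm}$ with independent standard normal coefficients. Apply Lemma~\ref{lem:basic}(2) to $g=e^{iH}$, with $\mc L_\psi$ the real span of the vectors $iX_j\psi$. We have $\E|x|^2\le2k^2u$. Since $\|X_j^{a\pm}-X_j\|\le2\epsilon$ and $\|e^{iH}-1-iH\|\le\|H\|^2/2$,
\[
\tfrac12\E\operatorname{dist}(x,\mc L_\psi)^2\le8k^2u\epsilon^2+\tfrac t4\E\|H\|^4\le\rho k^2/4+1 .
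\]
Consequently,
\begin{equation}\label{eq:up}
J[u\Sigma_*]\le k\log t+\rho k^2/4+1 .
\end{equation}

Take $A_0=8/\rho$. Combining \eqref{eq:tele}, \eqref{eq:low} and \eqref{eq:up} gives
\[
F(Ku)-F(u)\ge\tfrac38\rho k-\tfrac12\log t-11\ge\rho k/4 .
\]
Sum this over $u=t^{1/10}K^{-r}\ge1$, $r\ge1$. Since $F\ge0$,
\begin{equation}\label{eq:sum}
F(t^{1/10})\ge\frac{\rho k}4\Big\lfloor\frac{\log t}{10\log K}\Big\rfloor .
\end{equation}

\medskip\noindent\textbf{Step IV: return to the circuit.}
Let $g=\exp(i\sum_j\theta_jX_j)$, $g'=e^{i\bar\theta_kX_k}\cdots e^{i\bar\theta_1X_1}$ and $y=\sum_j|\theta_j|$. Since $X_j^2=1$, reduction modulo $2\pi$ has no effect on $g'$. Thus $\|g-1\|\le y$ and $\|g-g'\|\le y^2+\pi k/t$. Moreover,
\[
t^{3/2}\,\E(y^4+\pi ky^2/t)\le3k^4t^{-3/10}+\pi k^3t^{-2/5}\le1 .
\]
Lemma~\ref{lem:basic}(3) gives $\E\mc J(g')\ge F(t^{1/10})-3$. By \eqref{eq:block}, $\E\mc J(g')$ is the conditional mutual information in the statement. The claim follows from \eqref{eq:sum}.
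\end{proof}

\section{Proofs of Proposition \ref{prop:main} and Theorem \ref{thm:main}}\label{app:final}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $\eta=\alpha^2/16$, and take $c_1,c_2,A_0,t_1$ as above. Set
\begin{gather*}
A_1=\max\{4,2A_0\},\qquad s=\lceil A_1n/\lambda\rceil,\qquad k=qs\le2A_1B,\\
c_3=\min\{c_1/2,c_2/16\},\qquad t=\lfloor c_3T_*\log T_*\rfloor,\qquad L=\lfloor T_*/(4k)\rfloor .
\end{gather*}
Since $T_*\le N/n$ and $\log N\le2n$, we have $t\le c_1N$ and $k\ge A_0\log t$. For $C$ large and $c$ small, the hypotheses also give
\[
\max\{t_1,k^{50}\}\le T_*\le\eta t,\qquad Lk\ge T_*/8,\qquad\log(4|\mc V|)\le2\eta t .
\]
Realize the last $4sL$ steps of the circuit as independent blocks $\mathsf U_j=\mathsf U(\mathsf c_j,\bar\theta_j)$, $1\le j\le L$. Let $\psi^{(0)}$ be the vector entering the first block, and put $\psi^{(j)}=\mathsf U_j\psi^{(j-1)}$. Then $\psi^{(L)}$ has the law of $\mathbf U_l\pin$.

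Put $\kappa=c_2^2/8$, and suppose the event in \eqref{eq:main} has probability at least $e^{-\kappa L}$. Let $\QQ$ be the law conditioned on this event, and let $\Delta_j=\Delta(\psi^{(j)})$ under $\QQ$. By Lemma~\ref{lem:basic}(4), $\Delta_L\ge2\eta t$.

Let $\QQ_j$ be the law of $(\psi^{(j-1)},\mathsf c_j,\bar\theta_j)$ under $\QQ$. Let $\QQ_j'$ be the product of its first marginal with the unconditioned law of $(\mathsf c_j,\bar\theta_j)$. Put $\kappa_j=\KL(\QQ_j\|\QQ_j')$. The chain rule and convexity give
\[
\sum_j\kappa_j\le\KL(\QQ\|\PP)\le\kappa L\le\eta t .
\]
Let $Y=\sqrt t\,\psi^{(j-1)}+Z$ with a fresh $Z$. Given $(\mathsf c_j,\bar\theta_j)$, the laws of $Y$ and $\mathsf U_jY$ have the same relative entropy with respect to $\gamma$. Hence
\begin{equation}\label{eq:step}
\begin{aligned}
\Delta_j&=\Delta_{j-1}+I_{\QQ_j}(\mathsf c_j,\bar\theta_j;Y)-I_{\QQ_j}(\mathsf c_j,\bar\theta_j;\mathsf U_jY)\\
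&\le\Delta_{j-1}+\kappa_j-I_{\QQ_j}(\bar\theta_j;\mathsf U_jY|\mathsf c_j).
\end{aligned}
\end{equation}
In particular, $\Delta_j\ge\Delta_L-\kappa L\ge\eta t$ for every $j$. Proposition~\ref{prop:block} therefore applies under each $\QQ_j'$.

To transfer its conclusion to $\QQ_j$, we use the usual continuity bound for conditional entropy. Two laws at total variation distance $\varepsilon$ are mixtures with a common component of weight $1-\varepsilon$. Revealing the component lowers a conditional entropy by at most $\log2$. So any conditional entropy of a variable with at most $t^k$ values differs between the two laws by at most $\varepsilon k\log t+\log2$.

Apply this to the entropies of $\bar\theta_j$ given $\mathsf c_j$ and given $(\mathsf c_j,\mathsf U_jY)$. Pinsker's inequality gives $\varepsilon\le\sqrt{\kappa_j/2}$, so
\[
I_{\QQ_j}(\bar\theta_j;\mathsf U_jY|\mathsf c_j)\ge\big(c_2-\sqrt{2\kappa_j}\big)k\log t-2 .
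\]
By Cauchy--Schwarz, $\sum_j\sqrt{2\kappa_j}\le L\sqrt{2\kappa}=c_2L/2$. Summing \eqref{eq:step}, we obtain
\[
0\le\Delta_L\le\frac t2+3L-\frac{c_2}2Lk\log t\le T_*-\frac{c_2}{32}T_*\log T_* .
\]
This is impossible when $C$ is large. The event therefore has probability less than $e^{-\kappa L}\le\exp(-\kappa T_*/(16A_1B))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R=\lfloor c'T_*\rfloor$ and $m=\lceil T_*\log T_*\rceil$, where $c'>0$ is small. Since $B\ge n$, we have $n\le R\le T_*$ for $C$ large. Then $\log D=O(c'T_*\log T_*)$, so the hypothesis $D\le2^{m-2}$ of Proposition~\ref{prop:lip} holds.

Let $\mc V$ be the union of the sets from Propositions~\ref{prop:count} and~\ref{prop:lip}. It satisfies $\log|\mc V|=O_\alpha(c'T_*\log T_*)$. For $c'$ small enough, Proposition~\ref{prop:main} applies to $\mc V$ with overlap $\sqrt\alpha/2$. Outside its exceptional event,
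\[
\Count_\alpha(\mathbf U_l)>R,\qquad C^{\cb}_{S_m}(\ad_{\mathbf U_l^{\otimes m}})\ge R/4 .
\]
With \eqref{eq:convex}, the first inequality gives \eqref{eq:thm1}. Tensoring an observable with the identity shows that the second quantity is nondecreasing in $m$, which gives \eqref{eq:thm2}.
\end{proof}

\end{document}
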